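\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\CF}{\mathcal{CF}}
\newcommand{\SCF}{\mathcal{SCF}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sz}{\mathsf{z}}
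\newcommand{\sw}{\mathsf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\fr}{\mathrm{f.r.}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{The ring of stable characters of classical groups\\ over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ernst-West, Puder and Shomroni showed that the stable irreducible characters of $\GL_\bullet(q)$ span the same filtered algebra as an explicit multiplicative family of class functions. We extend this theorem to the linear, unitary, symplectic and orthogonal groups over an arbitrary finite ring, in every characteristic. The multiplicative family now consists of traces in Weil representations. We also show that the equality holds in every rank, and that no character of exponential size is missed: for every $C$, the irreducible characters of degree at most $C^N$ in large rank $N$ lie in finitely many stable families. As a by-product we prove the Weight Enumerator Conjecture of Nebe, Rains and Sloane.
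\end{abstract}

\section{Introduction}\label{sec:intro}

We fix a finite \emph{form ring}, as in unitary $K$-theory \cite{Bak}. It consists of a finite ring $R$ with $1$, not necessarily commutative, an anti-automorphism $r\mapsto r^*$, an additive involution $\tau$ of $R$ with $\tau(a^*rb)=b^*\tau(r)a$, and an additive group $\Lambda$ of $\tau$-fixed elements such that
\[
\{r\}:=r+\tau(r)\in\Lambda\qquad\text{and}\qquad r^*\Lambda r\subseteq\Lambda\qquad(r\in R).
\]
The maps $*$ and $\tau$ act on matrices entrywise, followed by transposition, and $\Lambda_n$ is the group of $\tau$-fixed $n\times n$ matrices with diagonal entries in $\Lambda$. A \emph{form} of rank $n$ is a matrix $f\in M_n(R)$ for which $h=f-\tau(f)$ is invertible. Its group is
\[
G(f)=\{g\in \GL_n(R)\mid g^*fg-f\in\Lambda_n\},
\]
the group preserving $v^*hv'$ and $v^*fv \bmod \Lambda$. For commutative $R$ and $*=\mathrm{id}$ we get the symplectic groups ($\tau=\mathrm{id}$, $\Lambda=R$) and the orthogonal groups of nonsingular quadratic forms ($\tau=-\mathrm{id}$, $\Lambda=0$). Nontrivial involutions give the unitary groups, and $R=S\times S^{\mathrm{op}}$ gives $\GL_n(S)$. We never assume that $2$ is invertible.

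Let $H_N=\left(\begin{smallmatrix}0&0\\ I_N&0\end{smallmatrix}\right)$ be the sum of $N$ hyperbolic planes. Fix a form $f_0$ of rank $n_0\ge0$, and put
\[
f_N=f_0\oplus H_N,\qquad n=n_0+2N,\qquad G_N=G(f_N).
\]
Following \cite{EPS}, let $\CF$ be the $\CC$-algebra of sequences of class functions on the groups $G_N$, two sequences being identified if they agree for large $N$.

For the groups $\GL_N(q)$, Ernst-West, Puder and Shomroni \cite[Thm.~1.3]{EPS} proved that four filtered subspaces of $\CF$ coincide. In particular, the stable irreducible characters have the same span as the functions $\tilde B(g)=\#\{M\mid Mg=BM\}$, which multiply by block sum of the matrices $B$. We now define the corresponding spaces for $G_\bullet$. The routine verifications behind the definitions are in Section~\ref{sec:weil}.

\subsection*{Weil data}

\begin{defn}
A \emph{metric module} is a finite left $R$-module $W$ with a perfect biadditive pairing $\beta\colon W\times W\to\QZ$ and maps $Q_a\colon W\to\QZ$, depending additively on $a\in\Lambda$, such that
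\begin{gather}
\beta(rx,y)=\beta(x,r^*y),\qquad \beta(y,rx)=\beta(x,\tau(r)y),\label{eq:beta}\\
Q_a(rx)=Q_{r^*ar}(x),\quad Q_{\{r\}}(x)=\beta(x,rx),\quad Q_a(x+y)=Q_a(x)+Q_a(y)+\beta(x,ay).\label{eq:Q}
\end{gather}
Its isometry group is $\Aut(W)$. A submodule $C$ is \emph{isotropic} if $\beta$ and all $Q_a$ vanish on it, and \emph{Lagrangian} if moreover $C=C^\perp$. For isotropic $C$, the \emph{reduction} $W_C=C^\perp/C$ is again a metric module.
\end{defn}

For $\Sp_{2N}(\mathbb Z/k)$, for example, these are the finite quadratic modules of level dividing $k$. For columns $x,y\in W^n$ and $a\in\Lambda_n$ put
\[
\beta(x,y)=\sum_i\beta(x_i,y_i),\qquad Q_a(x)=\sum_iQ_{a_{ii}}(x_i)+\sum_{i<j}\beta(x_i,a_{ij}x_j).
\]
Write $\ee(t)=e^{2\pi it}$. For a form $f$ of rank $n$, let $\cA(f,W)$ be the algebra with basis $u_x$, $x\in W^n$, and with the following product and action of $G(f)$:
\begin{equation}\label{eq:heis}
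u_xu_y=\ee(\beta(x,fy))\,u_{x+y},\qquad g_*u_x=\ee(Q_{g^*fg-f}(x))\,u_{gx}.
\end{equation}
It is the endomorphism algebra of a Hilbert space $\Omega(f,W)$ of dimension $|W|^{n/2}$. A \emph{lift} is a representation $\omega$ of $G(f)$ on $\Omega(f,W)$ such that conjugation by $\omega(g)$ is $g_*$. Lifts can be restricted along isometric embeddings of forms.

\begin{defn}
A \emph{Weil datum} $\bW$ is a metric module $W$ together with a lift $\omega_f$ for every form $f$, compatible with all restrictions. We write $\Omega_N(\bW)$ for the resulting representation of $G_N$.
\end{defn}

For isotropic $C$, the projection $p_C=|C|^{-n}\sum_{x\in C^n}u_x$ commutes with $G(f)$, and its image is $\Omega(f,W_C)$. This defines a Weil datum $\bW_C$. We call $\bW$ \emph{split} if some $\bW_C$ is the zero module with trivial lifts. A metric module having a Lagrangian carries exactly one split datum. Weil data are always taken up to isomorphism.

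\subsection*{The algebra $\cR$ and the space $\cR^\new$}

We have $\Omega_N(\bW)=\Omega(f_0,W)\otimes\CC[W^N]$. Let $\Gamma_W$ be the group of pairs $B=(b,T)$, where $b\in\Aut(W)$ and $T$ is a unitary operator on $\Omega(f_0,W)$ with $Tu_xT^{-1}=u_{bx}$. It is a central extension of $\Aut(W)$ by the circle $S^1$, and is simply $\Aut(W)\times S^1$ when $n_0=0$. It acts on $\Omega_N(\bW)$ by $T\otimes b$, commuting with $G_N$. Both groups preserve the \emph{new part}
\[
\Omega_N^\new(\bW)=\bigcap_{0\ne C\text{ isotropic}}\ker p_C .
\]
For $B\in\Gamma_W$ and $g\in G_N$ define
\[
\tilde B_N(g)=\tr\big(gB^{-1}\mid\Omega_N(\bW)\big),\qquad \tilde B^\new_N(g)=\tr\big(gB^{-1}\mid\Omega^\new_N(\bW)\big).
\]
Let $\cR_{\le m}$ and $\cR^\new_{\le m}$ be the subspaces of $\CF$ spanned by the $\tilde B$ and by the $\tilde B^\new$, over all $\bW$ with $|W|\le m$. Since $\Omega_N(\bW_1\oplus\bW_2)=\Omega_N(\bW_1)\otimes\Omega_N(\bW_2)$, we have
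\begin{equation}\label{eq:product}
\tilde B_1\cdot\tilde B_2=\widetilde{B_1\oplus B_2},
\end{equation}
so $\cR=\bigcup_m\cR_{\le m}$ is an algebra.

\subsection*{The spaces $\cT$ of theta lifts and $\cI$ of stable irreducible characters}

Let $\Irr(W)$ be the set of irreducible characters of $\Gamma_W$ in which $S^1$ acts by scalar multiplication. Then $\sum_{\chi\in\Irr(W)}\chi(1)^2=|\Aut(W)|$. Let $\theta_N(\bW,\chi)$ and $\eta_N(\bW,\chi)$ be the characters of $G_N$ on the multiplicity spaces of $\chi$ in $\Omega_N(\bW)$ and in $\Omega_N^\new(\bW)$. By orthogonality,
\begin{equation}\label{eq:fourier}
\tilde B_N=\sum_{\chi\in\Irr(W)}\overline{\chi(B)}\,\theta_N(\bW,\chi),\qquad \theta_N(\bW,\chi)=\int_{\Gamma_W}\chi(B)\,\tilde B_N\,dB,
\end{equation}
and the same formulas connect $\tilde B_N^\new$ with $\eta_N(\bW,\chi)$. The integral is a finite average, as the integrand is constant on cosets of $S^1$. Let $\cT_{\le m}$ and $\cI_{\le m}$ be spanned by the sequences $\theta(\bW,\chi)$ and $\eta(\bW,\chi)$ with $|W|\le m$. We call the $\eta(\bW,\chi)$ the \emph{stable irreducible characters}. Theorems \ref{thm:eta} and \ref{thm:degree} justify the name.

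\subsection*{The main results}

Let $\ell(W)$ denote the composition length of $W$.

\begin{theorem}\label{thm:main}
For every finite form ring, every $f_0$ and every $m\ge1$,
\[
\cR_{\le m}=\cR^\new_{\le m}=\cT_{\le m}=\cI_{\le m}.
\]
The same equalities hold, for every single $N\ge0$, between the spaces of class functions on $G_N$ spanned by the $N$-th terms of the generators. All of this remains true if $\bW$ is confined to a collection of Weil data closed under reduction, such as the split ones.
\end{theorem}

The passage between $\cR$ and $\cI$ is given by \eqref{eq:fourier} and the explicit formula \eqref{eq:R-Rnew} below. The split data for $\GL_\bullet(q)$ give back the theorem of \cite{EPS}, and in Section~\ref{sec:GL} we deduce that all four descriptions given there remain valid for $\GL_\bullet(S)$ over any finite ring $S$.

\begin{theorem}\label{thm:eta}
Each $\eta_N(\bW,\chi)$ is irreducible or zero. It is nonzero for $N\ge\ell(W)$, and as $N\to\infty$,
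\begin{equation}\label{eq:degree}
\eta_N(\bW,\chi)(1)\sim\frac{\chi(1)}{|\Aut(W)|}\,|W|^{n/2}.
\end{equation}
For every $N\ge0$, every irreducible character of $G_N$ equals $\eta_N(\bW,\chi)$ for exactly one pair $(\bW,\chi)$ with $\bW$ split.
\end{theorem}

The split datum attached to a small character may be very large. Once all Weil data are allowed, the filtration has a description which mentions only the degrees of characters.

\begin{theorem}\label{thm:degree}
There is a constant $\alpha$, depending only on the form ring and on $f_0$, such that every irreducible character $\pi$ of every $G_N$, $N\ge1$, equals some $\eta_N(\bW,\chi)$ with
\[
\pi(1)^{2/n}\le|W|\le\alpha\,\pi(1)^{\alpha/N}.
\]
For each integer $m\ge1$ and all large $N$, the characters $\eta_N(\bW,\chi)$ with $|W|\le m$ are pairwise distinct, and they are precisely the irreducible characters of $G_N$ of degree at most $m^{n/2}$.
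\end{theorem}

\begin{example}
Outside the linear case, the counting functions of \cite{EPS} do not suffice. Let $G_N=\Sp_{2N}(2)$ and let $\bW$ be the split datum on the hyperbolic quadratic plane over $\mathbb F_2$. Here $\Aut(W)=\{1,b\}$, where $b$ exchanges the two isotropic lines. There are two stable irreducible characters $\eta_\pm$, and
\[
\tilde 1(g)=|\ker(g-1)|=2+\eta_+(g)+\eta_-(g),\qquad \tilde b=\eta_+-\eta_- .
\]
Their degrees $(4^N\pm2^N-2)/2$ are not polynomials in $4^N$. So neither is the restriction of a stable class function of $\GL_{2N}(2)$.
\end{example}

Several special cases are known. For general linear groups over finite rings, the parametrization in Theorem~\ref{thm:eta} is due to Knop \cite{Kn1}, in the language of tensor envelopes, and to Crisp, Meir and Onn \cite{CMO}. Knop also computed the corresponding Grothendieck ring \cite{Kn2}. Thus Section~\ref{sec:GL} is largely a character-theoretic form of their work. Over fields of odd order, $\chi\mapsto\eta_N(\bW,\chi)$ is the eta correspondence of Gurevich and Howe \cite{GH1,GH2}. In that setting Montealegre-Mora and Gross \cite{MG} found the decomposition of Proposition~\ref{prop:decomposition} for symplectic groups, and Pan \cite{Pan} and Kriz \cite{Kr} have described the correspondence in detail, also outside the stable range. Operators indexed by Lagrangians span the commutant of the Clifford group in \cite{GNW}. Over finite fields, Guralnick, Larsen and Tiep \cite{GLT1,GLT2} compare the degree of a character with its level, with explicit constants; we make no attempt to optimize $\alpha$.

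To our knowledge, Theorems \ref{thm:main} and \ref{thm:eta} are new for symplectic, orthogonal and unitary groups over general finite rings, and Theorem~\ref{thm:degree} is new already for $\GL_N(\mathbb Z/p^k)$. Harman and Snowden \cite{HS}, who study interpolation categories over finite fields, single out classical groups over $\mathbb Z/p^k$ and quadratic spaces in characteristic $2$ as cases left to treat. Our proofs use no classification of characters. That of Theorem~\ref{thm:degree} adapts the theory of rank of Howe \cite{Ho} and Li \cite{Li} to degenerate forms over rings.

The main new ingredient is Proposition~\ref{prop:FFT}, which determines the invariant vectors of a split Weil representation in every rank. Its case $f=H_1$ leads to a proof of the Weight Enumerator Conjecture of Nebe, Rains and Sloane \cite{NRS2,Sl}, which is Theorem~\ref{thm:WEC}.

\subsubsection*{Paper organization and notation}
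Theorems \ref{thm:main} and \ref{thm:eta} are proved in Section~\ref{sec:proofs}, and Theorem~\ref{thm:degree} in Section~\ref{sec:small}. Section~\ref{sec:cor} describes the ring structure, Section~\ref{sec:GL} specializes to general linear groups, and Section~\ref{sec:WEC} treats weight enumerators. We write $\one_A$ for the indicator function of a set $A$, and $R^{1\times k}$ for the left module of rows of length $k$. An operator \emph{implements} an automorphism of $\cA(f,W)$ if it induces that automorphism by conjugation.

\section{Proof of the main results}\label{sec:proofs}

We first collect the formal properties of Weil representations. We then find their invariant vectors, and deduce the equalities $\cT_{\le m}=\cI_{\le m}$ on each $G_N$ and $\cR_{\le m}=\cR_{\le m}^\new$ in $\CF$.

\subsection{Weil representations}\label{sec:weil}

This subsection is an adaptation of standard material; compare \cite{We} and \cite[Ch.~5]{NRS2}.

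Put $\epsilon=\tau(1)$. Then $\tau(r)=r^*\epsilon$, $\epsilon^*\epsilon=1$ and $r^{**}\epsilon=\epsilon r$. By \eqref{eq:beta}, the left and right annihilators of a submodule $C\subseteq W$ agree. The map $C\mapsto C^\perp$ is an order-reversing involution on submodules, and $|C||C^\perp|=|W|$.

The identities \eqref{eq:beta} and \eqref{eq:Q} remain true for columns $x,y$, matrices $r$ of suitable sizes, and $a\in\Lambda_n$. They follow by expanding. For $Q_a(rx)=Q_{r^*ar}(x)$ it suffices to take $a=\{d\}$ or $a=\lambda E_{ii}$ with $\lambda\in\Lambda$, as these generate $\Lambda_n$.

In $\cA(f,W)$ we have $u_xu_y=\ee(\beta(x,hy))u_yu_x$, and the pairing $\beta(x,hy)$ is perfect. So this twisted group algebra has trivial centre and is a full matrix algebra. On its simple module $\Omega(f,W)$ we have $\tr u_x=0$ for $x\neq0$, and we choose an inner product making all $u_x$ unitary. An automorphism permuting the $u_x$ up to roots of unity is implemented by a unitary operator, unique up to a scalar. In particular, lifts are unitary, and two lifts differ by a linear character.

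\paragraph{Embeddings.}
An \emph{embedding} $j\colon f\to f'$ of forms of ranks $n,n'$ is an $n'\times n$ matrix with $j^*f'j-f\in\Lambda_n$. By \eqref{eq:Q},
\[
j_*u_x=\ee(Q_{j^*f'j-f}(x))\,u_{jx}
\]
defines an algebra homomorphism, and $(j'j)_*=j'_*j_*$. This includes the action \eqref{eq:heis}. Since $j^*h'j=h$, the matrix $j$ has a left inverse and $R^{n'}=jR^n\oplus(jR^n)^\perp$. Each $g\in G(f)$ extends by the identity to an element $g^j\in G(f')$. For example, two embeddings of $f$ in $f'$ with orthogonal images are exchanged by an element of $G(f')$ that fixes the orthogonal complement of both: extend the transposition in $G(f\oplus f)$. We call this element their \emph{swap}.

Let $\omega'$ be a lift for $f'$, and let $P$ be the projection onto $(jR^n)^\perp$. As $g^jP=P$, the operator $\omega'(g^j)$ commutes with $u_y$ for all $y\in PW^{n'}$. It is therefore a combination of the $u_x$ with $x\in jW^n$. So $\omega'(g^j)=j_*\omega(g)$ for a unique lift $\omega$ for $f$, the \emph{restriction} of $\omega'$. As a representation of $G(f)$, $\omega'$ is a multiple of $\omega$. Restriction is functorial, and restriction along an element of $G(f)$ is the identity.

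\paragraph{Reduction.}
Let $C$ be isotropic. The $u_x$ with $x\in C^n$ form a group which is permuted by $G(f)$. So $p_C$ is a $G(f)$-invariant orthogonal projection, of trace $|W|^{n/2}|C|^{-n}=|W_C|^{n/2}$. The operator $p_Cu_xp_C$ vanishes unless $x\in(C^\perp)^n$, and then it equals $u_xp_C$ and depends only on $x \bmod C^n$. This identifies $p_C\Omega(f,W)$ with $\Omega(f,W_C)$.

An operator implementing $g_*$ on $\Omega(f,W)$ restricts to one implementing $g_*$ on $\Omega(f,W_C)$, and is determined by it. Hence lifts for $W$ correspond bijectively to lifts for $W_C$. The map $u\mapsto p_Cup_C$, from $\cA(f,W)$ to $\cA(f,W_C)$, commutes with every $j_*$, so this bijection respects restriction. For isotropic $C\subseteq C'$ we have $(\bW_C)_{C'/C}=\bW_{C'}$.

\begin{lem}\label{lem:split}
If $\bW$ is split, then $G(f)$ fixes the line $p_L\Omega(f,W)$ pointwise for every Lagrangian $L$, and every reduction of $\bW$ is split.
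\end{lem}

\begin{proof}
By definition the first claim holds for some Lagrangian $L_0$. The trace of $p_Lp_{L_0}$ is a positive multiple of $|L\cap L_0|^n$. So the two lines are not orthogonal, and they carry the same character of $G(f)$. The second claim follows, because an isotropic $C$ lies in the Lagrangian $(L_0\cap C^\perp)+C$.
\end{proof}

\paragraph{Two models.}
Write vectors for $H_N$ as pairs $(p,s)\in R^N\times R^N$. The space $\Omega(H_N,W)$ is $\CC[W^N]$, with
\begin{equation}\label{eq:model}
u_{(y,0)}\delta_z=\ee(-\beta(z,y))\,\delta_z,\qquad u_{(0,y)}\delta_z=\delta_{y+z}.
\end{equation}
The vectors fixed by all $u_{(y,0)}$ are the multiples of $\delta_0$. For $b\in\GL_N(R)$ and $a\in\Lambda_N$, the group $G(H_N)$ contains
\[
\sd(b)(p,s)=((b^*)^{-1}p,\,bs),\qquad \sz(a)(p,s)=(p+as,\,s),\qquad \sw(p,s)=(-\epsilon s,\,p).
\]
For these three elements $g^*H_Ng-H_N$ equals $0$, $\mathrm{diag}(0,a)$ and $-\{H_N\}$. It follows that $\sd(b)$ and $\sz(a)$ are implemented by
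\begin{equation}\label{eq:parabolic}
\delta_z\mapsto\delta_{bz}\qquad\text{and}\qquad\delta_z\mapsto\ee(-Q_a(z))\,\delta_z,
\end{equation}
and that $\sw_*u_{(y,0)}=u_{(0,y)}$. The image of $p_C$ consists of the $C^N$-periodic functions supported on $(C^\perp)^N$. Consequently, if $B\in\Gamma_W$ preserves $C$, it acts on $\Omega_N(\bW_C)$ as an element $B_C\in\Gamma_{W_C}$ which does not depend on $N$.

For the second model let $X$ be a finite module, and let $\hat X=\Hom(X,\QZ)$ with $(r\xi)(x)=\xi(r^*x)$. Then $X\oplus\hat X$ is a metric module with
\[
\beta(x+\xi,x'+\xi')=\xi(x')+\xi'(\epsilon x),\qquad Q_a(x+\xi)=\xi(ax).
\]
Both summands are Lagrangian. Let $\HH(X)$ be the split datum, and let $v_0$ span the line of $\hat X$. The vectors $u_xv_0$, $x\in X^n$, form a basis, and $gu_xv_0=u_{gx}v_0$. Thus
\begin{equation}\label{eq:perm}
\Omega_N(\HH(X))\cong\CC[X^n],\quad\text{the permutation representation.}
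\end{equation}

\subsection{Invariant vectors}

\begin{prop}\label{prop:FFT}
Let $\bW$ be split and let $f$ be any form. The space of $G(f)$-fixed vectors in $\Omega=\Omega(f,W)$ is the sum of the lines $p_L\Omega$, over all Lagrangians $L\subseteq W$.
\end{prop}

\begin{proof}
The idea is to expand the indicator function of $G(f)\subseteq M_n(R)$ in quadratic phases. Each phase will produce one Lagrangian.

Fix a Lagrangian $L_0$ and $0\ne v_0\in p_{L_0}\Omega$. The vectors $u_xv_0$ span $\Omega$, so the fixed space is spanned by the vectors
\[
v=\sum_{g\in G(f)}\omega(g)u_xv_0=\sum_{g\in G(f)}\ee(Q_{g^*fg-f}(x))\,u_{gx}v_0,\qquad x\in W^n.
\]
Fix $x$. Let $\Psi$ be the nonempty set of additive maps $\psi\colon M_n(R)\to\QZ$ which extend the map $a\mapsto Q_a(x)$ on $\Lambda_n$. The average of $\ee(\psi(a))$ over $\Psi$ is $\ee(Q_a(x))$ if $a\in\Lambda_n$, and is $0$ otherwise. Hence
\[
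v=\frac1{|\Psi|}\sum_{\psi\in\Psi}\ee(-\psi(f))\,v_\psi,\qquad v_\psi=\sum_{g\in M_n(R)}\ee(\psi(g^*fg))\,u_{gx}v_0 .
\]
By Lemma~\ref{lem:split} it is enough to find, for each $\psi$, a Lagrangian $L$ with $v_\psi\in p_L\Omega$. Put
\[
K=\{(c,l)\in R^{1\times n}\times L_0\mid \psi(b^*c)+\beta(bx,l)=0\text{ for all }b\in R^{1\times n}\},\quad
L=\{cx+l\mid(c,l)\in K\}.
\]
Replacing $b$ by $r^*b$, and using that $*$ is bijective, shows that $K$ is a submodule. So is $L$.

For $k\times n$ matrices $b,c$ and $d\in M_k(R)$, evaluating $\psi$ on $\{b^*dc\}\in\Lambda_n$ gives
\begin{equation}\label{eq:psi}
\psi(b^*dc)+\psi(c^*\tau(d)b)=\beta(bx,dcx).
\end{equation}
Suppose that $l\in L_0^k$, that all $k$ rows of $(c,l)$ lie in $K$, and that $y=cx+l$. Then
\begin{equation}\label{eq:AB}
\psi(b^*dc)=-\beta(bx,dl),\qquad \psi(c^*db)=\beta(y,dbx).
\end{equation}
The first equality holds because the rows of $(dc,dl)$ lie in $K$. For the second, \eqref{eq:psi} and the first give $\psi(c^*db)=\beta(cx,dbx)+\beta(bx,\tau(d)l)$, and $\beta(bx,\tau(d)l)=\beta(l,dbx)$.

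\emph{$L$ is isotropic.} Let $y=cx+l$ and $y'=c'x+l'$ with $(c,l),(c',l')\in K$, and let $a\in\Lambda$. By \eqref{eq:AB} with $k=1$,
\[
\beta(y,y')=\beta(y,c'x)+\beta(cx,l')=\psi(c^*c')-\psi(c^*c')=0,\qquad Q_a(y)=\psi(c^*ac)+\beta(cx,al)=0 .
\]

\emph{$L$ is Lagrangian.} Let $w\in L^\perp$. The character $(c,l)\mapsto\beta(w,cx+l)$ of $R^{1\times n}\times L_0$ vanishes on $K$. By definition, $K$ is the annihilator of a group of characters parametrized by $b$. So by duality there is $b\in R^{1\times n}$ with
\[
\beta(w,cx+l)=\psi(b^*c)+\beta(bx,l)\qquad\text{for all }(c,l)\in R^{1\times n}\times L_0 .
\]
Taking $c=0$ shows that $l':=w-bx$ lies in $L_0^\perp=L_0$. Taking $l=0$ and using \eqref{eq:psi} gives
\[
0=\beta(bx,cx)-\psi(b^*c)+\beta(l',cx)=\psi(c^*\epsilon b)+\beta(cx,\epsilon l')\qquad\text{for all }c .
\]
Thus $\epsilon(b,l')\in K$. As $\epsilon$ is a unit, $(b,l')\in K$ and $w\in L$.

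\emph{$v_\psi$ lies in $p_L\Omega$.} Let $y=cx+l\in L^n$, where the rows of $(c,l)$ lie in $K$. By \eqref{eq:heis} and $u_lv_0=v_0$,
\[
u_yu_{gx}v_0=\ee\big(\beta(y,fgx)-\beta((g+c)x,fl)\big)\,u_{(g+c)x}v_0 .
\]
By \eqref{eq:AB} the exponent equals
\[
\psi(c^*fg)+\psi((g+c)^*fc)=\psi((g+c)^*f(g+c))-\psi(g^*fg).
\]
So $u_y$ carries the term of $v_\psi$ indexed by $g$ to the term indexed by $g+c$. Hence $u_yv_\psi=v_\psi$.
\end{proof}

\subsection{$\cT$ and $\cI$}

Let $\overline{\bW}$ be obtained from $\bW$ by negating $\beta$ and $Q$ and taking the complex conjugate lifts. Then
\[
\Omega_N(\overline{\bW}\oplus\bW')=\Hom(\Omega_N(\bW),\Omega_N(\bW')),
\]
with $u_{(x,x')}$ acting by $A\mapsto u_{x'}Au_x^{-1}$, and similarly for every form. The line of a Lagrangian $L\subseteq\overline W\oplus W'$ is spanned by an operator $A_L$ satisfying
\begin{equation}\label{eq:AL}
u_{x'}A_L=A_Lu_x\qquad\text{for all }(x,x')\in L^n .
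\end{equation}
If $\bW'=\bW$ and $L$ is the diagonal, then $A_L$ is scalar. So $\overline{\bW}\oplus\bW$ is always split. An element $(b,T)\in\Gamma_W$ acts as a multiple of $A_L$, where $L$ is the graph of $b$. By Lemma~\ref{lem:split} it commutes with $G_N$, as was claimed in Section~\ref{sec:intro}.

\begin{prop}\label{prop:hom}
Suppose that $\overline{\bW}\oplus\bW'$ is split. Then every isometry $W\to W'$ is an isomorphism of Weil data. For every $N$, the space $\Hom_{G_N}(\Omega_N^\new(\bW),\Omega_N^\new(\bW'))$ is spanned by the restrictions of the $A_L$, where $L$ runs over the graphs of these isometries.
\end{prop}

\begin{proof}
If $L$ is the graph of an isometry, then $A_L$ is invertible, induces that isometry on the $u_x$, and intertwines the lifts by Lemma~\ref{lem:split}. This holds for every form, which proves the first claim.

By Proposition~\ref{prop:FFT}, the $\Hom$ space is spanned by the compressions of all the $A_L$ to the new parts. If $C=L\cap W\ne0$, then $A_L=A_Lp_C$ by \eqref{eq:AL}. If $C'=L\cap W'\ne0$, then $A_L=p_{C'}A_L$. In both cases the compression is zero. Otherwise $L$ injects into both $W$ and $W'$. Since $|L|^2=|W||W'|$, it is then the graph of a bijection, which is an isometry because $L$ is isotropic.
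\end{proof}

Taking $\bW'=\bW$, we see that $\Gamma_W$ spans the commutant of $G_N$ on $\Omega_N^\new(\bW)$. By the double centralizer theorem, the nonzero characters among the $\eta_N(\bW,\chi)$, $\chi\in\Irr(W)$, are irreducible and pairwise distinct.

The orthogonal complement of $\Omega^\new_N(\bW)$ is $\sum_{C\ne0}\Omega_N(\bW_C)$. By induction on $|W|$ it equals $\sum_{C\ne0}\Omega_N^\new(\bW_C)$. Hence, for every $N$,
\begin{equation}\label{eq:T-I}
\theta_N(\bW,\chi)-\eta_N(\bW,\chi)\ \text{ is a sum of characters }\eta_N(\bW_C,\chi')\text{ with }C\ne0 .
\end{equation}

\subsection{$\cR$ and $\cR^\new$}

\begin{prop}\label{prop:decomposition}
The summation map $\bigoplus_{C}\Omega_N^\new(\bW_C)\to\Omega_N(\bW)$, where $C$ runs over all isotropic submodules, is surjective. If $N\ge\ell(W)$, then it is bijective, every $\eta_N(\bW,\chi)$ is nonzero, and for $B\in\Gamma_W$,
\begin{equation}\label{eq:R-Rnew}
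\tilde B_N=\sum_{C\ \mathrm{isotropic},\ BC=C}\big(\widetilde{B_C}\big)^\new_N .
\end{equation}
\end{prop}

\begin{proof}
Surjectivity was just noted. Assume $N\ge\ell(W)$. Let $t$ be the number of triples $(C,C',b)$ with $C,C'\subseteq W$ isotropic and $b\colon W_C\to W_{C'}$ an isometry. The preimage of the graph of $b$ in $C^\perp\oplus C'^\perp$ is a Lagrangian of $\overline W\oplus W$, and it determines the triple. So there are at least $t$ such Lagrangians.

Their lines are linearly independent. Indeed, in the model \eqref{eq:model} the line of $L$ is spanned by a vector $\xi_L\otimes\one_{L^N}$. Since $\ell(L)=\ell(W)\le N$, some $z\in L^N$ generates $L$, and $z$ lies in $L'^N$ for no other Lagrangian $L'$.

Each $\overline{\bW_C}\oplus\bW_{C'}$ is a reduction of $\overline{\bW}\oplus\bW$, and so is split. Proposition~\ref{prop:hom} therefore gives the last inequality in
\[
t\le\dim\End_{G_N}\Omega_N(\bW)\le\dim\End_{G_N}\Big(\bigoplus_C\Omega_N^\new(\bW_C)\Big)\le t .
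\]
Equality in the middle means that the summation map is injective. Equality on the right, for $C=C'=0$, gives $\dim\End_{G_N}\Omega^\new_N(\bW)=|\Aut(W)|=\sum_\chi\chi(1)^2$, so every $\chi$ occurs in the new part. Finally, $B$ maps the summand of $C$ to that of $BC$, and taking traces gives \eqref{eq:R-Rnew}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:fourier}, $\cR_{\le m}=\cT_{\le m}$ and $\cR^\new_{\le m}=\cI_{\le m}$, both in $\CF$ and on each $G_N$. The relation \eqref{eq:R-Rnew} is unitriangular with respect to $|W|$, and its terms do not depend on $N$. So $\cR_{\le m}=\cR^\new_{\le m}$ in $\CF$, by induction on $m$. In the same way \eqref{eq:T-I} gives $\cT_{\le m}=\cI_{\le m}$ on each $G_N$. These relations involve only $\bW$ and its reductions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
Irreducibility and nonvanishing were shown above. Let $U\subseteq W^N$ be the set of tuples generating $W$. Then $|U|\sim|W|^N$, and $\Aut(W)$ acts freely on $U$. The space $\Omega(f_0,W)\otimes\CC[U]$ lies in the new part, because the image of $p_C$ is supported on $(C^\perp)^N$. Its $\Gamma_W$-character vanishes off $S^1$. Hence
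\[
\eta_N(\bW,\chi)(1)\ge\frac{\chi(1)}{|\Aut(W)|}\,|W|^{n_0/2}|U| .
\]
Together with $\sum_\chi\chi(1)\,\eta_N(\bW,\chi)(1)\le|W|^{n/2}$, this proves \eqref{eq:degree}.

By \eqref{eq:perm}, $\Omega_N(\HH(R^{1\times n}))=\CC[M_n(R)]$ contains the regular representation of $G_N$. So by Proposition~\ref{prop:decomposition} and Lemma~\ref{lem:split}, every irreducible character is some $\eta_N(\bW,\chi)$ with $\bW$ split. If $\bW$ and $\bW'$ are split, then so is $\overline{\bW}\oplus\bW'$, and uniqueness follows from Proposition~\ref{prop:hom}.
\end{proof}

\section{Characters of small degree}\label{sec:small}

In this section we prove Theorem~\ref{thm:degree}. The main step extracts a Weil datum from an arbitrary representation of small dimension.

\subsection{Forms of large rank}

Call a matrix \emph{elementary} if it is a product of matrices $1+tE_{ij}$ with $i\ne j$.

\begin{lem}\label{lem:rows}
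Let $X$ be a finite module. Every $x\in X^M$ is carried by an elementary matrix to a vector supported on the first $\ell(X)$ coordinates. Every $x\in X^{2M}$ is carried by some $\sd(b)$, with $b$ elementary, to a vector supported on the first $2\ell(X)$ hyperbolic planes.
\end{lem}

\begin{proof}
If more than $\ell(X)$ coordinates are nonzero, one of them lies in the span of the earlier ones and can be cleared. Transpositions, with a sign, are elementary. This gives the first claim. For the second, apply the first to the $s$-coordinates, and then to the $p$-coordinates outside the first $\ell(X)$ planes.
\end{proof}

The next lemma is a form of surjective stability for unitary $K_1$. We include its short proof. Put $k=4\ell(R)+1$, and let $\cE_M$ be the normal closure in $G(H_M)$ of the elements $\sz(\{tE_{12}\})$, $t\in R$.

\begin{lem}\label{lem:K1}
For $M\ge k$ we have $G(H_M)=\cE_M\,G(H_k)$.
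\end{lem}

\begin{proof}
The element $\sw$ of the first plane conjugates $\sz(\{tE_{12}\})$ to $\sd(1+tE_{12})$. Permuting the planes, we see that $\sd(b)\in\cE_M$ for all elementary $b$.

Let $M>k$ and $g\in G(H_M)$, and let $j_i\colon H_1\to H_M$ be the inclusion of the $i$-th plane. Apply Lemma~\ref{lem:rows} with $X=R^{1\times2}$. After multiplying $g$ on the left by an element of $\cE_M$, we may assume that $gj_M$ is supported on the first $M-2$ planes. Let $\kappa$ be the swap of $gj_M$ and $j_{M-1}$, so that $\kappa j_M=j_M$. Choose $b$ elementary with $\sd(b)j_{M-1}=j_M$. Then $\kappa\,\sd(b)\kappa^{-1}g$ fixes the last plane pointwise, and so lies in $G(H_{M-1})$. Now use induction on $M$.
\end{proof}

Call $W$ \emph{anisotropic} if it has no nonzero isotropic submodule. Reduction by a maximal isotropic submodule gives an anisotropic module. By \eqref{eq:Q}, if $Q_a(w)=0$ for all $a\in\Lambda$, then $Rw$ is isotropic.

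\begin{lem}\label{lem:lifts}
There is $M_0$, depending only on the form ring, such that for $M\ge M_0$ and every $W$, every lift on $\Omega(H_M,W)$ belongs to a unique Weil datum. In particular, each $W$ carries finitely many Weil data.
\end{lem}

\begin{proof}
Let $M\ge k$. By Lemma~\ref{lem:K1}, a linear character of $G(H_{M+1})$ which is trivial on $G(H_M)$ is trivial. So restriction from lifts for $H_{M+1}$ to lifts for $H_M$ is injective. These sets are finite, possibly empty, so it is bijective for all $M$ beyond some $M_0(W)$.

Reduction does not change these sets and maps. To bound $M_0(W)$ uniformly, it is therefore enough to show that an anisotropic $W$ has $|W|\le|R|^{2|\Lambda|}$. Suppose $W$ is larger. We can successively choose $w_1,\dots,w_{|\Lambda|}$ with $w_{i+1}\in X_i^\perp\setminus X_i$, where $X_i=Rw_1+\dots+Rw_i$, because $|X_i^\perp|>|X_i|$. Among the $|\Lambda|+1$ characters $a\mapsto\sum_{i\le j}Q_a(w_i)$ of $\Lambda$, $0\le j\le|\Lambda|$, two coincide. So all $Q_a$ vanish on a nonzero vector $w_i+\dots+w_j$, and $W$ is not anisotropic.

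Thus a lift for $H_M$, $M\ge M_0$, extends uniquely to a compatible sequence of lifts for all the $H_{M'}$. A form $f$ of rank $n$ embeds in $H_n$ by $v\mapsto(fv,v)$. We are forced to define $\omega_f$ by restriction along an embedding in some $H_{M'}$. The result does not depend on the embedding: two embeddings, in $H_{M'}$ and in $H_{M''}$, have orthogonal images in $H_{M'+M''}$, where they differ by a swap. Hence the $\omega_f$ form a Weil datum.
\end{proof}

\begin{lem}\label{lem:distinct}
If $(\bW,\chi)\ne(\bW',\chi')$, then $\eta_N(\bW,\chi)\neq\eta_N(\bW',\chi')$ for all large $N$.
\end{lem}

\begin{proof}
Put $\bY=\overline{\bW}\oplus\bW'$, and suppose that the two characters agree for some $N$ with
\[
M:=N-2\ell(Y)>\max(M_0,\ell(Y)).
\]
They are nonzero. By Proposition~\ref{prop:hom} and the remark after it, it is enough to show that $\bY$ is split.

The representation $\Omega_N(\bY)$ has a nonzero fixed vector. Hence $\Omega(H_N,Y)$ has a nonzero $G(H_N)$-fixed vector $v$. Let $C\subseteq Y$ be maximal isotropic. Since $\Omega(H_N,Y)$ is a simple module, $p_Cu_xv\ne0$ for some $x\in Y^{2N}$. By Lemma~\ref{lem:rows} we may take $x$ supported on the first $2\ell(Y)$ planes. Then $p_Cu_xv$ is fixed by the group $G(H_M)$ of the other planes. So $\Omega(H_M,Y_C)=\CC[Y_C^M]$ has a nonzero fixed vector $v'$.

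By \eqref{eq:parabolic}, the support of $v'$ is stable under $\GL_M(R)$, and each $Q_a$, $a\in\Lambda_M$, is constant on it. By Lemma~\ref{lem:rows}, for each $i$ the support contains a tuple whose $i$-th entry is zero. Hence $Q_a(z_i)=0$ for all $a\in\Lambda$, all $i$ and all $z$ in the support. As $Y_C$ is anisotropic, $v'$ is a multiple of $\delta_0$. Being fixed by $\sw$, it is also fixed by all the translations $u_{(0,y)}$. So $Y_C=0$, and its lift for $H_M$ is trivial. By the uniqueness in Lemma~\ref{lem:lifts}, $\bY$ is split.
\end{proof}

\subsection{The rank argument}

Define the \emph{level} of an irreducible representation $\pi$ of $G_N$ as the least $|W|$ such that $\pi$ occurs in some $\Omega_N(\bW)$. For such a minimal $\bW$ it occurs in the new part, so its character is some $\eta_N(\bW,\chi)$. We saw in the proof of Theorem~\ref{thm:eta} that the level is at most $|R|^{2n}$.

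\begin{prop}\label{prop:level}
There is a constant $\alpha$ such that every irreducible representation $\pi$ of $G_N$, $N\ge1$, has level at most $\alpha(\dim\pi)^{\alpha/N}$.
\end{prop}

\begin{proof}
Enlarging $\alpha$, we may assume $N\ge2\max(M_0,2k)$.

\emph{Step 1: characters of $\Lambda_r$.} For $r\le N$, view $\Lambda_r$ as the upper left corner of $\Lambda_N$. Say that an additive map $\psi\colon\Lambda_r\to\QZ$ \emph{occurs} if
\[
\pi_\psi=\{v\in\pi\mid \sz(a)v=\ee(-\psi(a))v\text{ for all }a\in\Lambda_r\}
\]
is nonzero. On $F=R^{1\times r}$ put $\beta(c,d)=\psi(\{c^*d\})$ and $Q_a(c)=\psi(c^*ac)$. These satisfy \eqref{eq:beta} and \eqref{eq:Q}, although $\beta$ may have a nonzero radical $K$. The same two formulas give $\beta$ and $Q_a$ on columns of elements of $F$, that is, on matrices with $r$ columns. Put $\rk\psi=|F/K|$.

Suppose $\psi'$ extends $\psi$ to $\Lambda_{r+2}$, with corresponding modules $F'\supseteq F$ and $K'$. Then $F/K$ is a quotient of $F/(F\cap K')\subseteq F'/K'$. So $\rk\psi$ divides $\rk\psi'$, and
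\begin{equation}\label{eq:saturated}
\rk\psi'=\rk\psi\quad\Longrightarrow\quad K\subseteq K'\ \text{ and }\ F'=F+K'.
\end{equation}

\emph{Step 2: a Heisenberg group.} Put $M=N-r$, $f=H_M$ and $h=f-\tau(f)$. Write vectors for $H_N$ as $(p,v,s)$, where $p,s\in R^r$ belong to the first $r$ planes and $v\in R^{2M}$ to the others. For $c\in F^{2M}$ define $\sx(c)\in G(H_N)$ by
\[
\sx(c)(p,v,s)=(p-c^*hv-c^*fcs,\ v+cs,\ s).
\]
These elements commute with $\sz(\Lambda_r)$, as does the group $G(f)$ of the last $M$ planes. Direct multiplication gives, for $g\in G(f)$,
\[
\sx(d)\sx(c)=\sz(\{c^*fd\})\,\sx(c+d),\qquad g\,\sx(c)g^{-1}=\sz\big(c^*(g^*fg-f)c\big)\,\sx(gc).
\]
So the operators $U_c=\pi(\sx(c))^{-1}$ on $\pi_\psi$ satisfy the relations \eqref{eq:heis}:
\begin{equation}\label{eq:U}
U_cU_d=\ee(\beta(c,fd))\,U_{c+d},\qquad \pi(g)U_c\pi(g)^{-1}=\ee(Q_{g^*fg-f}(c))\,U_{gc}.
\end{equation}
The $U_c$ with $c\in K^{2M}$ commute with all $U_d$. On a common eigenspace of theirs, every other $U_c$ has trace zero. Representatives of $F^{2M}/K^{2M}$ therefore give linearly independent operators, and
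\begin{equation}\label{eq:rank-bound}
\dim\pi\ge(\rk\psi)^{N-r}\qquad\text{whenever $\psi$ occurs.}
\end{equation}

\emph{Step 3: the choice of $\psi$.} Start with $r=0$. As long as $r+2\le N/2$ and $\psi$ has an occurring extension to $\Lambda_{r+2}$ of larger rank, replace $\psi$ by that extension. The rank at least doubles each time. By \eqref{eq:rank-bound}, at the end
\begin{equation}\label{eq:r}
2^{r/2}\le\rk\psi\le(\dim\pi)^{2/N},\qquad\text{so}\qquad|R|^r\le(\dim\pi)^{4\log_2|R|/N}.
\end{equation}
If $r+2>N/2$, the level is at most $|R|^{2n}\le|R|^{2n_0+16+8r}$, and we are done. So assume that every occurring extension $\psi'$ of $\psi$ to $\Lambda_{r+2}$ has the same rank as $\psi$. Then \eqref{eq:saturated} applies to all of them.

\emph{Step 4: the radical acts trivially.} For $y\in F^M$ we have
\[
\sx((y,0))=\sz\begin{pmatrix}0&\tau(y)\\ y&0\end{pmatrix}.
\]
If $y$ has first row $y_1$ and no other nonzero row, this is $\sz(\{e_{r+1}^*y_1\})$, where the $e_i$ are the standard basis rows of $F'$. In this case $U_{(y,0)}$ acts on $\pi_{\psi'}$ as the scalar $\ee(\beta'(e_{r+1},y_1))$, where $\beta'$ is the pairing on $F'$. If $y_1\in K$, this scalar is $1$ by \eqref{eq:saturated}. As $\pi_\psi=\bigoplus_{\psi'}\pi_{\psi'}$, we get $U_{(y,0)}=1$. Conjugating by permutations of the planes and by $\sw$, and multiplying, we obtain $U_c=1$ for all $c\in K^{2M}$.

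Now take $g=\sz(a)\in G(f)$ with $a\in\Lambda_M$, and $c=(0,z)$ with $z\in K^M$, in \eqref{eq:U}. This gives $Q_a(z)=0$. Thus $W=F/K$ is a metric module, and the $U_c$ make $\pi_\psi$ a module over $\cA(f,W)$.

\emph{Step 5: a lift.} Write $\pi_\psi=\Omega(f,W)\otimes\Sigma$. By \eqref{eq:U}, each $g\in G(f)$ acts as $\omega_g\otimes\sigma_g$, where $\omega_g$ implements $g_*$ and $\sigma$ is a projective representation on $\Sigma$.

The subspace $\delta_0\otimes\Sigma$ is the fixed space of the $U_{(y,0)}$. It is stable under $\sz(\Lambda_{r+2})$, since $\sz(\Lambda_N)$ is abelian. For each $\psi'$ occurring in it, $\beta'(e_{r+1},F)=0$, and hence $\beta'(e_{r+1},F')=0$ by \eqref{eq:saturated}. Therefore the elements $\sz(\{e_{r+1}^*te_{r+2}\})$, $t\in R$, act trivially on $\delta_0\otimes\Sigma$, and $\sigma$ is scalar on them. They normally generate $\cE_M$ in $G(f)$. So $\sigma$ is scalar on $\cE_M$.

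Since $M\ge2k$, there are two copies $G',G''$ of $G(H_k)$ in $G(f)$ which act on disjoint sets of planes. Let $g'\in G'$ and $g''\in G''$. The operators $\omega_{g'}$ and $\omega_{g''}$ act on different tensor factors of $\CC[W^M]$, so they commute. Hence $\sigma_{g'}$ and $\sigma_{g''}$ commute. By Lemma~\ref{lem:K1}, every $\sigma_g$ is a scalar multiple of some $\sigma_{g'}$, and also of some $\sigma_{g''}$. So all the $\sigma_g$ commute, and they have a common eigenvector $\xi$. The action of $G(f)$ on $\Omega(f,W)\otimes\xi$ is a lift. As $M\ge M_0$, it belongs to a Weil datum $\bW$.

\emph{Step 6: conclusion.} The restrictions of $\pi$ and $\Omega_N(\bW)$ to $G(f)$ have a common constituent. By Frobenius reciprocity, $\pi$ occurs in $\Omega_N(\bW)\otimes\CC[G_N/G(f)]$. The group $G(f)$ is the pointwise stabilizer of the other $n_0+2r$ basis vectors. So $G_N/G(f)$ is an orbit in $X^n$, where $X=R^{1\times(n_0+2r)}$. By \eqref{eq:perm}, $\pi$ occurs in $\Omega_N(\bW\oplus\HH(X))$. Its level is at most $\rk\psi\cdot|R|^{2n_0+4r}$, and \eqref{eq:r} finishes the proof.
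\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
The first claim is Proposition~\ref{prop:level}, together with $\eta_N(\bW,\chi)(1)\le|W|^{n/2}$. It shows that an irreducible character of degree at most $m^{n/2}$ is some $\eta_N(\bW,\chi)$ with $|W|\le m':=\alpha m^{\alpha(n_0+2)/2}$. By Lemma~\ref{lem:lifts} there are finitely many pairs $(\bW,\chi)$ with $|W|\le\max(m,m')$. For large $N$, those with $|W|>m$ have degree greater than $m^{n/2}$, by \eqref{eq:degree}. Those with $|W|\le m$ are irreducible of degree at most $m^{n/2}$, and are distinct by Lemma~\ref{lem:distinct}.
\end{proof}

\section{Corollaries of the main results}\label{sec:cor}

Write $\SCF$ for the common union of the four filtrations in Theorem~\ref{thm:main}, and $\cR_{\bW}$ for the span of the functions $\tilde B$ attached to a single datum $\bW$. When $n_0=0$ we identify $b\in\Aut(W)$ with $(b,1)\in\Gamma_W$.

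\begin{cor}\label{cor:bases}
The $\eta(\bW,\chi)$ form a basis of $\SCF$, and so do the $\theta(\bW,\chi)$. The algebra $\SCF=\bigoplus_{\bW}\cR_{\bW}$ is graded by the monoid of Weil data.

If $n_0=0$, then the $\tilde b$ form a basis, as do the $\tilde b^\new$, where $(\bW,b)$ runs over the isomorphism classes of Weil data with an isometry. So $\SCF$ is the monoid algebra of these classes under orthogonal sum.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:distinct}, any finitely many of the $\eta(\bW,\chi)$ are orthonormal on $G_N$ for large $N$. So they form a basis of $\SCF$. The $\theta(\bW,\chi)$ with $|W|\le m$ span $\cI_{\le m}$, and their number is its dimension. The rest follows from \eqref{eq:product} and \eqref{eq:fourier}.
\end{proof}

\begin{cor}
The product of two stable irreducible characters is a finite sum of stable irreducible characters, with multiplicities that do not depend on $N$ for large $N$. The inner product on $G_N$ of two elements of $\SCF$ is eventually constant. If $n_0=0$, the eventual mean of $\tilde b$ is the number of $b$-stable Lagrangians when $\bW$ is split, and is $0$ otherwise.
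\end{cor}

\begin{proof}
The first two claims hold because $\SCF$ is an algebra with the eventually orthonormal basis $\eta(\bW,\chi)$. For the third, the mean of $\tilde b^\new$ is eventually $0$ unless $\bW$ is the zero module with trivial lifts, in which case $\tilde b^\new=1$. Now apply \eqref{eq:R-Rnew} and Lemma~\ref{lem:split}.
\end{proof}

\section{The general linear groups}\label{sec:GL}

Let $S$ be a finite ring and $R=S\times S^{\mathrm{op}}$, with $(s,t)^*=\tau(s,t)=(t,s)$ and $\Lambda$ the diagonal. Put $\iota=(1,0)$. Every form satisfies $f\equiv\iota h\bmod\Lambda_n$, so $g\mapsto\iota g$ identifies $G(f)$ with $\GL_n(S)$. The choices $n_0=0$ and $f_0=(\iota)$ give the groups $\GL_n(S)$ with $n$ even and odd. We merge them into one sequence indexed by $n$. The identities below have the same coefficients for both parities.

For a metric module $W$, the summands $X=\iota W$ and $\iota^*W$ are dual Lagrangians. So the split data are exactly the $\HH(X)$, for finite $S$-modules $X$, and the isometry group of $\HH(X)$ is $\Aut_S(X)$. The other Weil data are their twists by linear characters. We lift $B\in\Aut_S(X)$ to $\Gamma_W$ so that it fixes the line of $\hat X$ pointwise. This lift does not depend on $N$, since $B$ fixes $\one_{\hat X^N}$. It acts on $\CC[X^n]$ in \eqref{eq:perm} by permutations, so
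\[
\tilde B(g)=\#\{x\in X^n\mid gx=Bx\}.
\]
Let $\tilde B^\fr(g)$ be the number of such $x$ whose entries generate $X$.

For $n\ge2\ell(X)$, the group $\GL_n(S)$ is transitive on generating tuples. Indeed, by Lemma~\ref{lem:rows} two such tuples can be moved to $(x_0,0)$ and $(0,x_0')$, and both of these can be moved to $(x_0,x_0')$. Fix a generating tuple $x$, and let $P$ be the group of all $g$ such that $gx=B_gx$ for some $B_g\in\Aut_S(X)$. For an irreducible character $\chi$ of $\Aut_S(X)$, let $\chi\circ1$ be induced from the character $g\mapsto\chi(B_g)$ of $P$.

In this section we use only split data, and we filter by $|X|$. Thus $\cR_{\le m}$, $\cR^\fr_{\le m}$, $\cP_{\le m}$ and $\cI_{\le m}$ are spanned by the $\tilde B$, $\tilde B^\fr$, $\chi\circ1$ and $\eta(\HH(X),\chi)$ with $|X|\le m$.

\begin{theorem}\label{thm:GL}
For every finite ring $S$ and every $m\ge1$,
\[
\cR_{\le m}=\cR^\fr_{\le m}=\cP_{\le m}=\cI_{\le m}.
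\]
The union of these spaces is the polynomial algebra on the functions $\tilde B$, where $(X,B)$ runs over the indecomposable finite $S[t,t^{-1}]$-modules.
\end{theorem}

\begin{proof}
The isotropic submodules of $X\oplus\hat X$ are the $Y\oplus Z^\circ$, where $Y\subseteq Z\subseteq X$ and $Z^\circ\subseteq\hat X$ is the annihilator of $Z$. The corresponding reduction is $\HH(Z/Y)$. Its distinguished line is that of $Y\oplus Y^\circ$, which is spanned by $\one_{Y^n}\in\CC[X^n]$. If $B$ preserves $Y$ and $Z$, it fixes this vector, so it acts on the reduction as our lift of the induced automorphism $B_{Z/Y}$. Thus \eqref{eq:R-Rnew} becomes the first of the formulas
\begin{equation}\label{eq:GL}
\tilde B=\sum_{Y\subseteq Z}\widetilde{B_{Z/Y}}^{\,\new},\qquad
\tilde B=\sum_Z\widetilde{B_Z}^{\,\fr},\qquad
\tilde B^\fr=\sum_Y\widetilde{B_{X/Y}}^{\,\new},
\end{equation}
in which $Y,Z$ run over $B$-stable submodules. The second comes from sorting the solutions $x$ by their span. The third follows from the other two by induction on $|X|$. The formula for an induced character reads
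\[
\chi\circ1=\frac1{|\Aut_S(X)|}\sum_B\chi(B)\,\tilde B^\fr,
\]
and it can be inverted by orthogonality. With \eqref{eq:fourier}, this proves the equalities. The last claim follows from Corollary~\ref{cor:bases} and the Krull--Schmidt theorem.
\end{proof}

Let $S=\mathbb F_q$. Then $x$ is a matrix with $n$ rows and $P$ is a parabolic subgroup. The functions $\tilde B$, $\tilde B^\fr$ and $\chi\circ1$ are those of \cite{EPS}, because every square matrix over a field is conjugate to its transpose. By \eqref{eq:GL}, $\eta(\HH(X),\chi)$ is the component of $\chi\circ1$ orthogonal, for large $n$, to the lower filtration. By Pieri's rule, as in the proof of \cite[Prop.~2.5]{EPS}, the stable irreducible character attached to $\chi$ in that paper has the same description. So this case of Theorem~\ref{thm:GL} is \cite[Thm.~1.3]{EPS}.

\section{A proof of the Weight Enumerator Conjecture}\label{sec:WEC}

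We recall the setting of \cite[\S\S2--3]{NRS1}. A \emph{Type} $\rho=(R,V,\beta,\Phi)$ consists of a finite ring $R$, a finite left module $V$, a perfect pairing $\beta\colon V\times V\to\QZ$, and an additive group $\Phi$ of maps $V\to\QZ$, subject to the following conditions.
\begin{itemize}
\item The pairings $\beta(v,rv')$, $r\in R$, are distinct, and their set is closed under exchanging $v$ and $v'$.
\item $\Phi$ contains the maps $v\mapsto\beta(v,rv)$ and is closed under $\phi\mapsto\phi(r\,\cdot)$.
\item Each $\phi\in\Phi$ satisfies $\phi(v+v')-\phi(v)-\phi(v')=\beta(v,\lambda(\phi)v')$ for some $\lambda(\phi)\in R$.
\end{itemize}
Then \eqref{eq:beta} defines $*$ and $\tau$, and with $\Lambda=\lambda(\Phi)$ we obtain a form ring. Extend $\beta$ and each $\phi$ to $V^k$ by summing over the coordinates. A \emph{code of Type $\rho$} and length $k$ is a submodule $L=L^\perp$ of $V^k$ on which $\Phi$ vanishes. Its \emph{complete weight enumerator} is the image of $\one_L\in\CC[V]^{\otimes k}$ in $\mathrm{Sym}^k\CC[V]$.

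The \emph{Clifford--Weil group} $\mathcal C(\rho)\le\GL(\CC[V])$ is generated by the operators
\begin{equation}\label{eq:CW}
\delta_z\mapsto\delta_{rz},\qquad \delta_z\mapsto\ee(\phi(z))\delta_z,\qquad
\delta_z\mapsto|\iota V|^{-1/2}\sum_{w\in\iota V}\ee(\beta(w,\nu z))\,\delta_{w+(1-\iota)z}.
\end{equation}
Here $r\in R^\times$, $\phi\in\Phi$, and $\iota$ is an idempotent with $\iota=\mu\nu$ and $\iota^*=\nu\mu$ for some $\mu\in\iota R\iota^*$ and $\nu\in\iota^*R\iota$.

\begin{theorem}\label{thm:WEC}
For every Type $\rho$ over every finite ring, the invariant ring $(\mathrm{Sym}\,\CC[V])^{\mathcal C(\rho)}$ is spanned by the complete weight enumerators of the codes of Type $\rho$.
\end{theorem}

Nebe, Rains and Sloane proved this generalization of Gleason's theorem for products of matrix rings over chain rings, and conjectured it in general \cite{NRS2,Sl}. The statement in higher genus is the case of a matrix ring. We use three results of theirs, which hold for every Type. They are stated in \cite[\S\S3--4]{NRS1} and proved in \cite[Ch.~5]{NRS2}; for (c) see also the correction \cite{GNR}.
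\begin{enumerate}
\item[(a)] The group $\mathcal C(\rho)$ is finite, and it fixes $\one_L$ for every code $L$ of Type $\rho$.
\item[(b)] The group $G(H_1)$ is generated by the $\sd(r)$, the $\sz(a)$, and the matrices
$\sw_\iota=\left(\begin{smallmatrix}1-\iota^*&\nu\\-\epsilon^{-1}\mu^*&1-\iota\end{smallmatrix}\right)$.
(This is the image in $\GL_2(R)$ of their generating set for the hyperbolic co-unitary group.)
\item[(c)] The number of scalar matrices in $\mathcal C(\rho)$ is the least positive length of a code of Type $\rho$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:WEC}]
Every invariant of degree $k$ is the image of an invariant $F\in\CC[V]^{\otimes k}=\CC[V^k]$. On this space the generators act by the formulas \eqref{eq:CW} with $V^k$ in place of $V$. Assume $F\ne0$. By (c), $k$ is a multiple of the length of some code, so there is a code $L_0\subseteq V^k$ of Type $\rho$.

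The maps $\phi\in\ker\lambda$ are additive. Their common kernel in $V^k$ is a submodule $D\supseteq L_0$, so $D^\perp\subseteq L_0$. Hence $W=D/D^\perp$ is a metric module, with $Q_{\lambda(\phi)}=\phi$, and $L_0/D^\perp$ is a Lagrangian. Give $W$ its split datum. The function $F$ is supported on $D$, by its invariance under $\ker\lambda$. It equals its own Fourier transform (take $\iota=\nu=1$), so it is $D^\perp$-periodic. Thus $F$, like $\one_{L_0}$, is a function on $W$. Evaluating the invariance equations at the points of $D$, we see that each operator \eqref{eq:CW} for $W$ has a nonzero multiple which fixes both $F$ and $\one_{L_0}$.

The complex conjugates of these operators implement the generators in (b) on $\Omega(H_1,W)=\CC[W]$. For $\sd(r)$ and $\sz(a)$ this is \eqref{eq:parabolic}. The matrix $\sw_\iota^*H_1\sw_\iota$ has zero diagonal, so $\sw_\iota$ acts by
\[
u_{(y,0)}\mapsto u_{((1-\iota^*)y,\,-\epsilon^{-1}\mu^*y)},\qquad u_{(0,z)}\mapsto u_{(\nu z,\,(1-\iota)z)} .
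\]
The images of the $u_{(y,0)}$ fix $\one_{\iota W}$, because $\epsilon^{-1}\mu^*\in\iota R$. So $\sw_\iota$ is implemented by
\[
\delta_z\mapsto u_{(\nu z,\,(1-\iota)z)}\one_{\iota W}=\sum_{w\in\iota W}\ee(-\beta(w,\nu z))\,\delta_{w+(1-\iota)z},
\]
as claimed.

An operator that implements $g\in G(H_1)$ and fixes $\one_{L_0}$ is the value at $g$ of the split lift. By (b), $\overline F$ is therefore fixed by $G(H_1)$. By Proposition~\ref{prop:FFT}, $\overline F$, and hence $F$, is a combination of indicator functions of Lagrangians of $W$. Their preimages in $D$ are codes of Type $\rho$. Together with (a), this proves the theorem.
\end{proof}

\end{document}
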